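\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bxi}{\boldsymbol\xi}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}

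\title[The Clozel--Ullmo problem for period maps]{The Clozel--Ullmo problem for period maps\\ and the rigidity of Weil--Petersson volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D07, 32G20, 14J32, 14G35}
\keywords{Period map, Hecke correspondence, Weil--Petersson metric, measure-preserving map}

\begin{document}
\begin{abstract}
Clozel and Ullmo asked whether a volume-preserving correspondence of a locally symmetric variety is a Hecke correspondence. Mok and Ng completed the answer for irreducible domains. We solve this problem for every generically immersive period map, with the volume form replaced by any nonzero power of the Hodge or Weil--Petersson form. We also prove a local statement. If the metric has no locally symmetric factor, every holomorphic germ preserving the volume is a branch of one of finitely many algebraic Hecke correspondences. For simple monodromy, germs which preserve the volume only on average are again branches of Hecke correspondences. In particular, for Calabi--Yau threefolds with Zariski dense monodromy, a germ of the Weil--Petersson volume form determines the rational variation of Hodge structure up to finite covers.
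\end{abstract}
\maketitle

\section{Introduction}

All varieties are complex. Let $S$ be a smooth connected quasi-projective variety of dimension $m\ge1$, and let $\VV$ be a polarized variation of $\ZZ$-Hodge structure on $S$. We say that $\VV$ is of \textbf{Calabi--Yau type} if the smallest nonzero step $L$ of its Hodge filtration has rank one. For a local holomorphic generator $\Omega$ of $L$, put
\[
 \omega=-i\partial\bar\partial\log\|\Omega\|^2 .
\]
This form is semipositive. We call $\VV$ \textbf{nondegenerate} if $\omega^m\not\equiv0$. In the introduction, $\VV$ and $\VV'$ are always nondegenerate and of Calabi--Yau type.

For a family of Calabi--Yau manifolds, $\omega$ is the Weil--Petersson form. For an arbitrary variation $\mathbb U$ with generically immersive period map, the variation $\bigotimes_k\bigwedge^{\operatorname{rank}F^k}\mathbb U$ is nondegenerate of Calabi--Yau type, and its form $\omega$ is the Hodge metric of $\mathbb U$. This includes the Bergman metric of a Shimura variety and the Siegel metric on the moduli space of curves.

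On an arithmetic quotient $S=\Gamma\backslash D$ of a bounded symmetric domain, Hecke correspondences preserve the invariant volume. Clozel and Ullmo \cite{CU03} asked for the converse. In terms of the local branches $f_1,\dots,f_N$ of a correspondence, the question is to solve
\begin{equation}\label{eq:CU}
 \sum_{j=1}^N c_j\,f_j^*\omega^p=\omega^p,\qquad c_j>0,
\end{equation}
for $p=m$. They settled the case $m=1$, and Mok and Ng \cite{MN12} settled the case where $D$ is irreducible of dimension at least two. Mok \cite{Mok12} studied $p=1$, Yuan \cite{Yuan17} studied intermediate values of $p$, and Fang, Huang and Xiao \cite{FHX20} treated symmetric spaces of compact type.

In all of these works the source is locally an open subset of a flag variety. A general period image is a transcendental submanifold of positive codimension, and it has no transitive group of isometries. The question in \cite{CU03} was stated for locally symmetric varieties, but it makes sense for every period map, and we know of no earlier answer outside the symmetric case. We answer it in this generality.

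We need two objects attached to $\VV$. On the universal cover $\widetilde S$, the lines $L_z$ lie in a fixed vector space $V_\CC$ and define a map $\phi:\widetilde S\to\PP(V_\CC)$. The Zariski closure $X$ of its image is a flag variety of the connected algebraic monodromy group. Let $T\subseteq V_\QQ$ be the smallest rational subspace whose complexification contains every $L_z$. The image $\fg(\VV)$ of the monodromy Lie algebra in $\End T$ is a rational variation of Hodge structure of weight zero, with a flat Lie bracket.

Let $(S',\VV')$ be a second such pair with $\dim S'=m$. An \textbf{algebraic correspondence} is an irreducible $m$-dimensional subvariety $Z\subset S\times S'$ dominating both factors. It is a \textbf{Hecke correspondence} if $\fg(\VV)$ and $\fg(\VV')$ become isomorphic, as rational variations of Hodge structure with Lie bracket, on a finite \'etale cover of a dense open subset of $Z$. For $S=S'=\Gamma\backslash D$, this says that $Z$ comes from a $\QQ$-automorphism of the adjoint group preserving $D$. A \textbf{germ} is a biholomorphism from a small ball $B\subset S$ onto an open subset of $S'$. It is a \textbf{branch} of $Z$ if its graph lies in $Z$. We fix an integer $p$ with $1\le p\le m$.

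\begin{maintheorem}[Invariant correspondences]\label{thm:A}
Let $f_1,\dots,f_N:B\to S$ be branches of algebraic correspondences satisfying \eqref{eq:CU}. Then all these correspondences are Hecke correspondences.
\end{maintheorem}

There is no hypothesis on the monodromy. In particular, Theorem~\ref{thm:A} covers Shimura varieties whose domain is reducible.

Away from the symmetric case, algebraicity need not be assumed. We say that $\omega$ has a \textbf{symmetric factor} if, near some point where it is positive, it is a product of K\"ahler metrics one of which is locally symmetric of positive dimension. The other factor may be a point.

\begin{maintheorem}[Algebraicity of volume-preserving germs]\label{thm:B}
Suppose that $\omega$ has no symmetric factor. Then there are finitely many Hecke correspondences in $S\times S'$ with the following property. Every germ $f:B\to S'$ such that $f^*\omega'^{\,p}=c\,\omega^p$ for a constant $c>0$ is a branch of one of them.
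\end{maintheorem}

The hypothesis cannot be dropped, since a symmetric factor gives continuous families of local holomorphic isometries. Our third theorem treats \eqref{eq:CU} for arbitrary germs. It is the counterpart, for non-symmetric period maps, of the local theorem of Mok and Ng.

\begin{maintheorem}[Sums of germs]\label{thm:C}
Suppose that the complex monodromy Lie algebra acts on $X$ through a simple Lie algebra, and that $\omega$ is not locally symmetric. If germs $f_1,\dots,f_N:B\to S$ satisfy \eqref{eq:CU}, then each $f_j$ is a branch of a Hecke correspondence.
\end{maintheorem}

\begin{remark}
We do not know whether Theorem~\ref{thm:C} holds for non-simple monodromy when there is no symmetric factor. Theorem~\ref{thm:A} proves this for algebraic germs, and Theorem~\ref{thm:B} proves it for $N=1$.
\end{remark}

For two classical moduli problems the conclusions become concrete.

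\begin{maintheorem}[Calabi--Yau threefolds and curves]\label{thm:D}
\leavevmode
\begin{enumerate}
\item Let $\mathcal Y\to S$ and $\mathcal Y'\to S'$ be smooth projective families of Calabi--Yau threefolds with $b_1=0$ over bases of the same dimension. Assume that both have generically injective Kodaira--Spencer map and monodromy Zariski dense in $\Sp(H^3)$. Let $f$ be a germ preserving the Weil--Petersson volume up to a constant. Then $f$ is an isometry, it is a branch of an algebraic correspondence, and there is a flat isomorphism of Hodge structures $H^3(\mathcal Y_s,\QQ)\simeq H^3(\mathcal Y'_{f(s)},\QQ)$.
\item Let $S$ be the moduli space of curves of genus $g\ge4$ with a level structure of level at least three, and let $\omega$ be the Siegel metric. If germs $f_j$ satisfy \eqref{eq:CU}, then each $f_j$ induces the identity of $M_g$.
\end{enumerate}
\end{maintheorem}

Section~\ref{sec:poles} extends $\omega^p$ to a rational function of two sets of variables and determines its poles. The commutativity of the Higgs field forces a pole along every Schubert divisor, and these poles determine $\phi$. This gives Theorem~\ref{thm:A}. Section~\ref{sec:alg} proves Theorem~\ref{thm:B} by comparing jets of period images. Sections~\ref{sec:sums} and~\ref{sec:app} prove Theorems~\ref{thm:C} and~\ref{thm:D}.

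Several of the tools have a history. The passage to two variables is due to Calabi \cite{Cal53}, and Hu, L\"u and Zuo \cite[Proposition~2.6]{HLZ26} apply it to a Hodge norm to control local monodromy. Polar sets of such kernels are compared in \cite{HY14,FHX20}. The observation that monodromy normalizes the symmetries of a period image is familiar from functional transcendence \cite{BT19}, and Cecotti \cite{Cec20} discusses the resulting restriction on Killing fields in special geometry. Algebraic families of jets of period maps are used by Urbanik \cite{Urb23}.

\section{The poles of a Hodge form}\label{sec:poles}

We introduce flag maps in Section~\ref{sec:flag} and the two-variable form in Section~\ref{sec:kernel}. Section~\ref{sec:key} computes its polar divisor. In Section~\ref{sec:recover} we recover the flag map from this divisor and prove Theorem~\ref{thm:A}. We freely replace $S$ by a finite \'etale cover of a dense open subset, and $B$ by a smaller ball. By the identity theorem, this does not affect our statements.

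\subsection{Flag maps}\label{sec:flag}

Let $\VV$ be any polarized variation of $\ZZ$-Hodge structure on $S$. Let $H$ be the identity component of the Zariski closure of its monodromy in $\operatorname{GL}(V_\CC)$, and let $\fh$ be its Lie algebra. After a finite cover, the monodromy lies in $H$. When several variations on $S$ are given, $H$ refers to their direct sum. We use the following facts.
\begin{enumerate}
\item[(H1)] The group $H$ is semisimple and defined over $\QQ$, and the monodromy invariants of a polarized variation form a constant subvariation \cite[\S4]{Del71}, \cite[\S7]{Sch73}. Pullback by a dominant morphism does not change $H$.
\item[(H2)] The flat bundle has an algebraic structure with regular singularities. The Hodge subbundles, and the flat subbundles of all tensor constructions, are algebraic \cite{Del70}, \cite[Theorem~4.13]{Sch73}.
\item[(H3)] The algebra $\fh$ is a subvariation of $\End\VV$ \cite[Theorem~1]{And92}.
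\end{enumerate}

At $z\in\widetilde S$ write $\fh=\bigoplus_k\fh^k$, where $\fh^k$ raises the Hodge index by $k$. Complex conjugation exchanges $\fh^k$ and $\fh^{-k}$. The values $\theta(\xi)$ of the Higgs field commute with each other, and they lie in $\fh^{-1}$. Indeed, $\theta(\xi)$ normalizes $\fh$, so it differs from an element of $\fh^{-1}$ by a nilpotent element of the commutant of $H$. By (H1), this element is central in the commutant. The commutant is a semisimple algebra, so the element is zero.

The grading is given by an element $\mathsf e\in\fh$ with $\bar{\mathsf e}=-\mathsf e$. The real points of $\fh^0$ form a compact Lie algebra. Choose a maximal torus in it. Its complexification is a Cartan subalgebra of $\fh$, and conjugation sends each root to its negative. In particular, every ideal of $\fh$ is graded and stable under conjugation. Choose positive roots so that all of them have nonnegative degree.

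The parabolic subalgebras $\fh_z^{\ge0}$ vary holomorphically, with derivative $\operatorname{ad}\theta$. Integrating $\theta$ along paths shows that they are all conjugate under $H$. Let $X$ be a conjugacy class of parabolic subalgebras, one of which contains $\fh^{\ge0}_z$. That member is unique, and we denote it by $\phi(z)$. We call $\phi:\widetilde S\to X$ a \textbf{flag map}. It is holomorphic and equivariant under monodromy, and
\begin{equation}\label{eq:dphi}
 d\phi(\xi)=\theta(\xi)\cdot\phi(z)\qquad(\xi\in T_z\widetilde S).
\end{equation}
The image of any ball is Zariski dense in $X$. Its closure equals that of $\phi(\widetilde S)$, which is stable under monodromy and hence under $H$.

Let $I(X)$ be the set of simple roots $\alpha$ whose negative root space does not fix $\phi(z)$. They have positive degree. They index the equivariant quotients $X\to X_\alpha$ of Picard number one, and we write $\phi_\alpha$ for the flag map to $X_\alpha$.

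Suppose that $\VV$ is of Calabi--Yau type. Then $L_z$ is stable under $\fh_z^{\ge0}$, and $z\mapsto[L_z]$ satisfies \eqref{eq:dphi}. It therefore stays in one $H$-orbit, and it is a flag map. This is the map $\phi:\widetilde S\to X$ of the introduction. The kernel of $\fh_\QQ\to\End T$ is an ideal, so $\fg(\VV)$ is a quotient variation of $\fh_\QQ$.

\begin{lemma}\label{lem:goursat}
Let $\phi$ and $\phi'$ be flag maps on $\widetilde S$. Suppose that $\phi'=\iota\circ\phi$ on a ball, for a morphism $\iota:X\to X'$.
\begin{enumerate}
\item The morphism $\iota$ is $H$-equivariant.
\item If $\phi$ and $\phi'$ are attached to variations $\VV$ and $\VV'$ of Calabi--Yau type, then $\fg(\VV')$ is a quotient of $\fg(\VV)$. If $\iota$ is an isomorphism, then $\fg(\VV)\simeq\fg(\VV')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity holds on all of $\widetilde S$. Thus $\iota$ commutes with monodromy on a Zariski dense subset of $X$, which proves (1).

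Let $\mathfrak n$ be the kernel of $\fh_\QQ\to\fg(\VV)$. It acts trivially on $X$, and hence on $X'$. Being semisimple, it annihilates every line $L'_z$. The subspace which it annihilates is rational, so it contains $T'$. Hence $\fh_\QQ\to\fg(\VV')$ factors through $\fg(\VV)$. If $\iota$ is an isomorphism, the two kernels agree by symmetry.
\end{proof}

\subsection{The form in two variables}\label{sec:kernel}

Let $\overline X$ be the conjugate variety of $X$. The group $H$ acts algebraically on $X\times\overline X$ by $g(x,y)=(gx,\bar gy)$. For $o=\phi(z)$, the stabilizers of $o$ in the two factors are opposite parabolic subgroups. The orbit of $(o,o)$ is therefore open. Denote its reduced complement by
\[
 \cD(X)\subset X\times\overline X .
\]
This is a homogeneous fibre bundle over either factor. Its fibre is the complement of the big cell, that is, the union of the Schubert divisors. Its irreducible components are the inverse images $\cD_\alpha$ of the divisors $\cD(X_\alpha)$, for $\alpha\in I(X)$.

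Let $\VV$ be of Calabi--Yau type, and let $Q$ be the flat Hermitian form given by the polarization. We take it to be linear in the first variable and positive on $L$. It is negative definite on the next Hodge component, and $Q(gu,\bar gv)=Q(u,v)$ for $g\in H$. For $\xi\in T_xX$ and $\eta\in T_yX$, put
\[
 b(\xi,\eta)=-\partial_\xi\bar\partial_\eta\log Q(\hat x,\hat y),
\]
where $\hat x$ and $\hat y$ are local holomorphic lifts to $V_\CC$. This is a rational tensor on $X\times\overline X$. It is regular outside $\cD(X)$, and
\begin{equation}\label{eq:invariance}
 b(g\xi,\bar g\eta)=b(\xi,\eta).
\end{equation}
On the subspace $E=\fh^{-1}\cdot o$ of $T_oX$, it is the positive definite form
\begin{equation}\label{eq:positive}
 b(u\cdot o,v\cdot o)=-\frac{Q(u\Omega,v\Omega)}{Q(\Omega,\Omega)}\qquad(u,v\in\fh^{-1}).
\end{equation}
The pullback of $b$ to the diagonal of $\widetilde S$ is the Hermitian form of $\omega$.

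A \textbf{Hodge form} on $S$ is a sum
\[
 \sigma=\sum_{j=1}^Nc_j\,\omega_j^p,\qquad c_j>0,
\]
where the $\omega_j$ come from nondegenerate variations $\VV_j$ of Calabi--Yau type on $S$. The map $\phi=(\phi_1,\dots,\phi_N)$ is a flag map to a closed orbit $X\subseteq\prod X_j$, with $I(X)=\bigcup I(X_j)$. We call it the flag map of $\sigma$.

Write $T^pX$ for the variety of $p$-tuples $\bxi=(\xi_1,\dots,\xi_p)$ of tangent vectors at a common point. Define a rational function on $T^pX\times\overline{T^pX}$ by
\[
 \Phi(\bxi,\boldsymbol\eta)=\sum_jc_j\det\bigl(b_j(\xi_r,\eta_s)\bigr)_{1\le r,s\le p}.
\]
Up to a universal constant, the values of $\Phi(d\phi\,\bxi,d\phi\,\boldsymbol\eta)$ for tuples at the same point of $\widetilde S$ are the coefficients of $\sigma$. A function which is holomorphic in $z$, antiholomorphic in $w$ and zero for $z=w$ vanishes identically. Hence any linear identity between pullbacks of Hodge forms by germs gives the same identity between the functions $\Phi$, for tuples at arbitrary pairs of points.

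\subsection{The polar divisor}\label{sec:key}

Let $J\subseteq T^pX$ be the Zariski closure of $d\phi(T^p\widetilde S)$. It is irreducible, and it is also the closure of $d\phi(T^pB)$ for any ball $B$. It is stable under monodromy, hence under $H$. Its smooth locus $J^\circ$ is thus a homogeneous fibre bundle over $X$. The fibres are irreducible, because parabolic subgroups are connected.

\begin{proposition}\label{prop:poles}
The polar set of $\Phi$ on $J^\circ\times\overline{J^\circ}$ is the whole inverse image of $\cD(X)$.
\end{proposition}

\begin{proof}
The inverse image of each $\cD_\alpha$ is irreducible. Suppose that $\Phi$ has no pole along one of them. Then $\Phi$ is regular outside the inverse images of the $\cD_\beta$ with $\beta\ne\alpha$.

Choose a general point $z\in\widetilde S$ and a general $p$-tuple of tangent vectors at $z$. Let $\bxi$ be its image under $d\phi$, and put $o=\phi(z)$. Then $\bxi\in J^\circ$, and the image of $\bxi$ in each $T_oX_j$ is linearly independent. Since $\phi_\alpha$ is nonconstant, $\xi_1$ has nonzero image in $T_oX_\alpha$. The function
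\[
 F(g)=\Phi(g\bxi,\bxi)
\]
is regular at every $g\in H$ with $(go,o)\notin\bigcup_{\beta\ne\alpha}\cD_\beta$.

\medskip\noindent\emph{Step 1: $F$ on the big cell.}
Let $M$, $U^+$ and $U^-$ be the connected subgroups with Lie algebras $\fh^0$, $\fh^{>0}$ and $\fh^{<0}$. By \eqref{eq:dphi}, the image of $\bxi$ in $T_oX_j$ lies in $E_j=\fh^{-1}\cdot o$. Let $w_j\in\bigwedge^pE_j$ be its wedge product, and put
\[
 w=(\sqrt{c_j}\,w_j)_j\in\bigoplus_j\textstyle\bigwedge^pE_j .
\]
The forms \eqref{eq:positive} give this space a positive definite inner product. By \eqref{eq:invariance}, the adjoint of $l\in M$ is $\bar l^{-1}\in M$.

The group $U^+$ fixes $o$ and acts trivially on each $E_j$, and $\overline{U^-}=U^+$. Using \eqref{eq:invariance} again, we obtain
\begin{equation}\label{eq:bigcell}
 F(u^-lu^+)=\langle lw,w\rangle\qquad(u^\pm\in U^\pm,\ l\in M).
\end{equation}

\medskip\noindent\emph{Step 2: a negative weight.}
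Let $R$ be the $M$-module generated by $w$. We claim that $R$ has a weight $\mu$ with $\langle\mu,\alpha^\vee\rangle\le-2$.

For a simple root $\delta$ of degree one, let $\mathfrak u_\delta$ be the span of the root vectors $e_{-\beta}$, where $\beta$ runs over the roots of degree one involving $\delta$. Then $\fh^{-1}=\bigoplus_\delta\mathfrak u_\delta$. Each $\mathfrak u_\delta$ is an irreducible $M$-module, generated by the highest weight vector $e_{-\delta}$.

Choose $j$ with $\alpha\in I(X_j)$, and identify $E_j$ with the sum of the $\mathfrak u_\delta$ for $\delta\in I(X_j)$. Let $A\subseteq E_j$ be the $p$-plane with Pl\"ucker vector $w_j$. It is the projection of a space of values of $\theta$, and these values commute. The bracket of two projections is the part of the original bracket which involves no simple root of positive degree outside $I(X_j)$. Hence $A$ is abelian.

Since $\xi_1$ has nonzero image in $T_oX_\alpha$, the root $\alpha$ has degree one and $A$ has nonzero projection to $\mathfrak u_\alpha$. By irreducibility, after translating $A$ by an element of $M$ we may assume that some vector of $A$ has a nonzero $e_{-\alpha}$-component.

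Choose a cocharacter $\chi$ of the maximal torus which vanishes on $\alpha$, is positive on the other simple roots, and takes distinct values on the roots of degree one. This is possible because two distinct roots of degree one cannot differ by a multiple of $\alpha$. The limit
\[
 A_0=\lim_{t\to\infty}\chi(t)A
\]
is abelian, is spanned by root vectors, and contains $e_{-\alpha}$. If $e_{-\beta}\in A_0$, then $\alpha+\beta$ is not a root, so $\langle\beta,\alpha^\vee\rangle\ge0$. The weight $\mu$ of the Pl\"ucker vector of $A_0$ therefore satisfies $\langle\mu,\alpha^\vee\rangle\le-2$. This vector lies in the module generated by $w_j$, which is a quotient of $R$. The claim follows.

\medskip\noindent\emph{Step 3: a curve meeting only $\cD_\alpha$.}
Let $g_t\in H$ be the image of
\[
 \begin{pmatrix}t&-1\\1&0\end{pmatrix}
 =\begin{pmatrix}1&0\\t^{-1}&1\end{pmatrix}
 \begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}
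 \begin{pmatrix}1&-t^{-1}\\0&1\end{pmatrix}
\]
under the homomorphism $\operatorname{SL}_2\to H$ attached to $\alpha$. The left side is defined for all $t\in\CC$. For $l,l'\in M$ and $\beta\in I(X)\setminus\{\alpha\}$, the element $lg_tl'$ fixes the image of $o$ in $X_\beta$. Thus $F(lg_tl')$ is regular at $t=0$. For $t\neq0$, \eqref{eq:bigcell} gives
\[
 F(lg_tl')=\langle\alpha^\vee(t)\,l'w,\ \bar l^{-1}w\rangle .
\]
By linearity, $\langle\alpha^\vee(t)u,u'\rangle$ is regular at $t=0$ for all $u,u'\in R$. Taking $u=u'\neq0$ of weight $\mu$ gives $t^{\langle\mu,\alpha^\vee\rangle}\|u\|^2$, which has a pole. This is a contradiction.
\end{proof}

\subsection{Recovering the flag map}\label{sec:recover}

\begin{lemma}\label{lem:recognition}
Let $X$ and $X'$ be targets of flag maps, and let $\cJ$ be a smooth irreducible variety with smooth morphisms $\pi:\cJ\to X$ and $\pi':\cJ\to X'$. Suppose that $\cD(X)$ and $\cD(X')$ have the same inverse image in $\cJ\times\overline\cJ$. Then $\pi'=\iota\circ\pi$ for an isomorphism $\iota:X\to X'$.
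\end{lemma}

\begin{proof}
Write $\mathcal O(\cD(X))=\mathcal A\boxtimes\mathcal B$, and let $q$ be an equation of $\cD(X)$. The bundle $\mathcal A$ is defined by the sum of all Schubert divisors, so it is very ample. The sections $q(\cdot,y)$ span a nonzero subspace of $H^0(X,\mathcal A)$ which is stable under the universal cover of $H$. By the Borel--Weil theorem, they span the whole space. It is enough here to let $y$ run over a dense open set. Define $\mathcal A',\mathcal B',q'$ in the same way.

Shrink $\cJ$ so that the pullbacks of these bundles are trivial. The pullbacks of the two divisors are reduced, because the morphisms are smooth. Thus $q'/q$ is a unit on $\cJ\times\overline\cJ$. By Rosenlicht's theorem \cite{Ros61}, a unit on a product of irreducible varieties is a product of units on the factors. Hence $\pi'^*H^0(X',\mathcal A')$ equals $\pi^*H^0(X,\mathcal A)$ multiplied by a unit on $\cJ$. The two maps from $\cJ$ to projective space then differ by a linear isomorphism, which restricts to the required $\iota$.
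\end{proof}

\begin{proposition}\label{prop:rigidity}
Let $\sigma$ and $\sigma'$ be Hodge forms on $S$ and $S'$, with flag maps $\phi$ and $\phi'$. If a germ $f:B\to S'$ satisfies $f^*\sigma'=\sigma$, then $\phi'\circ f=\iota\circ\phi$ on $B$ for an isomorphism $\iota:X\to X'$.
\end{proposition}

Here and below, we fix lifts of small balls to the universal covers.

\begin{proof}
The Zariski closure of
\[
 \{(d\phi\,\bxi,\ d\phi'\,df\,\bxi):\bxi\in T^pB\}\subseteq J\times J'
\]
is irreducible and dominates both factors. Let $\cJ$ be a dense open subset of it which maps smoothly to $J^\circ$ and to $J'^\circ$. By Section~\ref{sec:kernel}, we have $\Phi=\Phi'$ on $\cJ\times\overline\cJ$. Polar divisors are compatible with smooth pullback. Proposition~\ref{prop:poles} therefore shows that $\cD(X)$ and $\cD(X')$ have the same inverse image. Now apply Lemma~\ref{lem:recognition}, and note that a dense subset of $T^pB$ maps into $\cJ$.
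\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $f_0=\mathrm{id}$. Since the germs are algebraic, the Zariski closure of $(f_0,\dots,f_N)(B)$ in $S^{N+1}$ has dimension $m$. Let $S^\sharp$ be a dense open subset on which all projections $\pi_j$ are \'etale. By real analyticity,
\[
 \pi_0^*\omega^p=\sum_{j\ge1}c_j\,\pi_j^*\omega^p
\]
on $S^\sharp$. Both sides are Hodge forms. Apply Proposition~\ref{prop:rigidity} to the identity germ of $S^\sharp$. It shows that the flag map of each $\pi_j^*\VV$ is obtained from that of $\pi_0^*\VV$ by composing with a morphism. By Lemma~\ref{lem:goursat}, $\pi_j^*\fg(\VV)$ is a quotient of $\pi_0^*\fg(\VV)$ on a finite \'etale cover. The ranks are equal, so the quotient map is an isomorphism.
\end{proof}

\section{Algebraicity of local equivalences}\label{sec:alg}

Proposition~\ref{prop:rigidity} reduces Theorem~\ref{thm:B} to germs which intertwine two flag maps. Section~\ref{sec:fields} shows that a period image has no infinitesimal symmetry unless there is a symmetric factor. Section~\ref{sec:jets} deduces algebraicity from the absence of such symmetries.

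\subsection{Vector fields tangent to a period image}\label{sec:fields}

Let $\phi:\widetilde S\to X$ be a flag map. We first note that it comes from algebraic data. View $X$ in a Grassmannian of $\fh$, and hence in some $\PP(\bigwedge^r\fh)$. By (H2), it defines an algebraic family $\mathcal X\to S$. The unique member of $\mathcal X_s$ containing $F^0\fh_s$ is an algebraic section of this family. Thus we may shrink $S$ so that $\phi$ has constant rank. Put
\[
 \fs(\phi)=\{v\in H^0(X,T_X): v(\phi(z))\in\operatorname{im}d\phi_z\ \text{for all }z\in\widetilde S\}.
\]
By the identity theorem, it suffices to check the condition on a ball. This space is a Lie algebra. It is stable under monodromy, and hence under $H$.

\begin{lemma}\label{lem:fields}
If $\fs(\phi)\ne0$, then $\fs(\phi)$ contains a simple ideal $\fk$ of $\fh$ which acts nontrivially on $X$.
\end{lemma}

\begin{proof}
Write $X=\prod X_i$ according to the simple ideals $\fk_i$ acting nontrivially. Then $H^0(X,T_X)=\bigoplus\mathfrak a_i$, with $\mathfrak a_i=H^0(X_i,T_{X_i})$. Every vector field on $X_i$ has a zero, so $\mathfrak a_i$ has no nonzero $\fk_i$-invariant element. Bracketing a nonzero element of $\fs(\phi)$ with a suitable $\fk_i$, we find that $\fs_i=\fs(\phi)\cap\mathfrak a_i$ is nonzero.

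The Lie algebra $\mathfrak b=\fk_i+\fs_i$ acts faithfully and irreducibly on $H^0(X_i,-K_{X_i})$, and its centre is zero. It is therefore semisimple, and $\mathfrak b=\fs_i\oplus\mathfrak c$ for an ideal $\mathfrak c$.

Suppose that $\mathfrak c\ne0$. Then $X_i=Y_1\times Y_2$ with both factors of positive dimension, and the group $K_i$ with Lie algebra $\fk_i$ acts diagonally and transitively. The stabilizer of a point of $Y_1$ is a proper parabolic subgroup of $K_i$ which is transitive on $Y_2$. Its unipotent radical fixes one point of $Y_2$, and hence every point. Since $\fk_i$ is simple, $K_i$ acts trivially on $Y_2$, which is absurd. Thus $\mathfrak c=0$ and $\fk_i\subseteq\fs_i$.
\end{proof}

\begin{lemma}\label{lem:symmetric}
Let $\phi$ be the flag map of a nondegenerate variation of Calabi--Yau type. If $\fs(\phi)\ne0$, then $\omega$ has a symmetric factor. If moreover $\fh$ acts on $X$ through a simple Lie algebra, then $\dim X=m$ and $\omega$ is locally symmetric.
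\end{lemma}

\begin{proof}
Take $\fk$ from Lemma~\ref{lem:fields}, and write $\fh=\fk\oplus\fk'$ and $X=X_1\times X_2$ accordingly. The image of a small ball is a product $U_1\times Y_2$, with $U_1$ open in $X_1$. At any of its points $o$, formula \eqref{eq:dphi} gives
\[
 T_oX_1=\fk^{-1}\cdot o,\qquad T_oY_2\subseteq\fk'^{-1}\cdot o .
\]
Let $u\in\fk^{-1}$ and $v\in\fk'^{-1}$. Then $\bar u\in\fk^1$ commutes with $v$ and annihilates $\Omega$, so
\[
 Q(u\Omega,v\Omega)=-Q(\Omega,v\bar u\Omega)=0 .
\]
By \eqref{eq:positive}, the two factors are orthogonal. Since $\omega$ is closed, it is a product metric.

Let $\mathsf e_\fk$ be the component in $\fk$ of the grading element at $o$. The element $\exp(\pi i\,\mathsf e_\fk)$ is real, so it preserves $b$. It fixes $o$, acts trivially on $X_2$, and acts by $-1$ on $T_oX_1$. Hence $U_1$ is locally symmetric. In the simple case, $X_2$ is a point.
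\end{proof}

\subsection{Jets and the proof of Theorem~\ref{thm:B}}\label{sec:jets}

\begin{proposition}\label{prop:algebraic}
Let $\phi:\widetilde S\to X$ and $\phi':\widetilde S'\to X'$ be flag maps, with $\fs(\phi)=0$. There are finitely many irreducible subvarieties $Z\subseteq S\times S'$, dominating both factors, with the following properties.
\begin{enumerate}
\item On some ball in the smooth locus of each $Z$, the pullbacks of $\phi$ and $\phi'$ differ by an isomorphism $X\to X'$.
\item If a germ $f$ satisfies $\phi'\circ f=\iota\circ\phi$ for an isomorphism $\iota$, then its graph lies in one of the $Z$.
\end{enumerate}
If $\phi$ and $\phi'$ are generically immersive, then each $Z$ is an algebraic correspondence.
\end{proposition}

\begin{proof}
We may assume that both maps have constant rank. For $s\in S$, parallel transport to $s$ identifies the local image of $\phi$ with a germ of a submanifold $Y_s\subseteq\mathcal X_s$.

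The $k$-th infinitesimal neighbourhood $Y_s^{(k)}$ of its base point depends algebraically on $s$. To see this, lift the algebraic section of $\mathcal X$ locally to a section $\tau$ of $\bigwedge^r\fh$. Choose \'etale coordinates, and a subset $t$ of them whose coordinate directions map isomorphically onto the image of $d\phi$. Then $Y_s^{(k)}$ is parametrized by
\[
 \sum_{|\kappa|\le k}(\nabla^\kappa\tau)(s)\,t^\kappa/\kappa!,
\]
and the connection $\nabla$ is algebraic.

The triples $(s,s',\iota)$ with $\iota:\mathcal X_s\to\mathcal X'_{s'}$ an isomorphism form a scheme of finite type, since isomorphisms preserve the anticanonical polarization. The conditions $\iota(Y_s^{(k)})=Y_{s'}'^{(k)}$ for all $k$ define a Zariski closed subset $\mathcal Z$. Its points are the triples with $\iota(Y_s)=Y'_{s'}$.

Let $f$ and $\iota$ be as in (2), and fix $z_0\in B$. Use the flat trivializations over $B$ and $f(B)$. We claim that near $(z_0,f(z_0),\iota)$ the set $\mathcal Z$ is the manifold
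\begin{equation}\label{eq:leaf}
 \{(z,z',\iota):\phi'(z')=\iota\phi(z)\}.
\end{equation}
This manifold lies in $\mathcal Z$, because $\iota$ identifies the local images of $\phi$ and $\phi'$.

If the claim fails, there are points $(z_k,z'_k,\iota a_k)\in\mathcal Z$ converging to $(z_0,f(z_0),\iota)$, with $1\ne a_k\in\operatorname{Aut}X$. Let $Y$ be the local image of $\phi$ at $z_0$, and let $Y_1\Subset Y$ be a connected neighbourhood of $\phi(z_0)$. For large $k$, the automorphism $a_k$ maps an open subset of $Y_1$ into $Y$. By the identity theorem, it maps all of $Y_1$ into $Y$. Write $a_k=\exp(\epsilon_kv_k)$, with $\|v_k\|=1$ and $\epsilon_k\to0$. A limit of the $v_k$ is a nonzero vector field tangent to $Y_1$. This contradicts $\fs(\phi)=0$ and proves the claim.

Thus \eqref{eq:leaf} is open in an irreducible component of $\mathcal Z$. Let $Z$ be the closure of the image of that component in $S\times S'$. It has the same dimension as \eqref{eq:leaf}, satisfies (1), and contains the graph of $f$. Only finitely many such $Z$ occur, since $\mathcal Z$ has finitely many components. If both maps are immersions, \eqref{eq:leaf} is the graph of $f$, so $\dim Z=m$.
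\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Lemma~\ref{lem:symmetric} gives $\fs(\phi)=0$. By Proposition~\ref{prop:rigidity}, every germ in the statement satisfies $\phi'\circ f=\iota\circ\phi$ for an isomorphism $\iota$. By Proposition~\ref{prop:algebraic}, it is a branch of one of finitely many algebraic correspondences. Property (1) of that proposition and Lemma~\ref{lem:goursat} show that these are Hecke correspondences.
\end{proof}

\begin{remark}\label{rem:criterion}
The proof uses only $\fs(\phi)=0$. For $(S',\VV')=(S,\VV)$, its conclusion excludes continuous families of local holomorphic isometries. Hence $\omega$ has a symmetric factor if and only if $\fs(\phi)\ne0$. In particular, there is no symmetric factor when $\fh$ acts on $X$ through a simple Lie algebra and $\dim X>m$.
\end{remark}

\section{Sums of germs}\label{sec:sums}

For transcendental germs, the terms of \eqref{eq:CU} do not live on a common algebraic base, so their poles could cancel. We show that two terms can share a pole only if the corresponding germs are algebraically related.

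\subsection{Irreducibility of the polar divisors}

\begin{lemma}\label{lem:irreducible}
Suppose that $\dim X_\alpha\ge2$. Let $\pi:\cJ\to X_\alpha$ be a smooth morphism from an irreducible quasi-projective variety. Then the inverse image of $\cD(X_\alpha)$ in $\cJ\times\overline\cJ$ is irreducible.
\end{lemma}

\begin{proof}
The inverse image is flat over $\overline\cJ$, so it suffices to treat a general fibre. This fibre is $\pi^{-1}(gD)$, where $D$ is the Schubert divisor and $g\in H$ is general. Extend $\pi$ to a morphism $\hat\pi$ on a smooth projective compactification $\hat\cJ$. Since $D$ is ample and $\dim X_\alpha\ge2$, Stein factorization shows that $\hat\pi^{-1}(gD)$ is connected.

Schubert varieties are normal \cite{RR85}, and the morphism $H\times\hat\cJ\to X_\alpha$ given by $(g,x)\mapsto g^{-1}\hat\pi(x)$ is smooth. The inverse image of $D$ is therefore normal, and so is its general fibre $\hat\pi^{-1}(gD)$ over $H$. Being connected and normal, this fibre is irreducible. So is its nonempty open subset $\pi^{-1}(gD)$.
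\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

We now assume the hypotheses of Theorem~\ref{thm:C}. Let $\fk$ be the simple ideal through which $\fh$ acts on $X$.

\begin{lemma}\label{lem:onenode}
For every $\alpha\in I(X)$, we have $\fs(\phi_\alpha)=0$ and $\dim X_\alpha\ge2$. If a germ $f:B\to S$ satisfies $\phi_\beta\circ f=\iota\circ\phi_\alpha$ for an isomorphism $\iota:X_\alpha\to X_\beta$, then $f$ is a branch of an algebraic correspondence.
\end{lemma}

\begin{proof}
Suppose that $\fs(\phi_\alpha)\ne0$. By Lemma~\ref{lem:fields}, $\phi_\alpha$ is a submersion, so $T_oX_\alpha=\fk^{-1}\cdot o$. The highest root of $\fk$ involves $\alpha$, and therefore has degree one. It involves every simple root of $\fk$, so $\alpha$ is the only one of positive degree. Then $X=X_\alpha$, and $\omega$ is locally symmetric by Lemma~\ref{lem:symmetric}. This is excluded, so $\fs(\phi_\alpha)=0$. A nonconstant map to a curve is generically a submersion, and hence $\dim X_\alpha\ge2$.

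Apply Proposition~\ref{prop:algebraic} to $\phi_\alpha$ and $\phi_\beta$. It gives a subvariety $Z\subseteq S\times S$ containing the graph of $f$. We must show that $\dim Z=m$.

Pull $\VV$ back to the smooth locus of $Z$ by the two projections, and let $\fh_Z$ be the joint monodromy Lie algebra. For each projection, exactly one simple ideal of $\fh_Z$ acts nontrivially on the corresponding copy of $X$. It also acts nontrivially on each quotient of Picard number one. By Lemma~\ref{lem:goursat}(1), the two ideals coincide.

Let $\xi$ be a tangent vector at a general point of $Z$ which is killed by the first projection. Then $\theta(\xi)$ lies in the kernel of the action of $\fh_Z$ on the first variation. This kernel is an ideal which does not contain the common simple ideal. It therefore acts trivially on the second copy of $X$. By \eqref{eq:dphi} and nondegeneracy, $\xi$ is also killed by the second projection. Thus $\xi=0$, and $\dim Z=m$.
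\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $f_0=\mathrm{id}$. Call $j,k\in\{0,\dots,N\}$ equivalent if $f_k\circ f_j^{-1}$ is a branch of an algebraic correspondence. By Theorem~\ref{thm:A}, it suffices to show that every index is equivalent to $0$.

Suppose that $C$ is a class not containing $0$. The Zariski closure of $(f_j)_{j\in C}(B)$ has dimension $m$. Hence $\sum_{j\in C}c_jf_j^*\omega^p$ is the pullback, by a germ, of a Hodge form on an open subset of that closure. Let $\Phi_C$ and $J_C$ be the function and the variety attached to this Hodge form.

Consider the Zariski closure of the image of
\[
 T^pB\longrightarrow(T^pX)^{N+1},\qquad \bxi\longmapsto(d\phi\,df_j\,\bxi)_{0\le j\le N}.
\]
Let $\cJ$ be a dense open subset which maps smoothly to $J_C^\circ$ and to each of the $N+1$ copies of $X$. Let $\mathcal E_{j,\alpha}\subset\cJ\times\overline\cJ$ be the inverse image of $\cD(X_\alpha)$ under the $j$-th projection. These divisors are irreducible by Lemmas~\ref{lem:irreducible} and~\ref{lem:onenode}.

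Fix $j\in C$ and $\alpha\in I(X)$. By Proposition~\ref{prop:poles}, $\Phi_C$ has a pole along $\mathcal E_{j,\alpha}$. Equation \eqref{eq:CU} expresses $\Phi_C$ on $\cJ\times\overline\cJ$ as a linear combination of the terms with indices outside $C$. Thus $\mathcal E_{j,\alpha}=\mathcal E_{k,\beta}$ for some $k\notin C$ and some $\beta$. Lemma~\ref{lem:recognition} gives an isomorphism $\iota$ with
\[
 \phi_\beta\circ f_k=\iota\circ\phi_\alpha\circ f_j .
\]
By Lemma~\ref{lem:onenode}, the indices $j$ and $k$ are equivalent. This is a contradiction.
\end{proof}

\section{Calabi--Yau threefolds and curves}\label{sec:app}

For symplectic monodromy, a Hecke correspondence identifies the original Hodge structures as well as the adjoint ones.

\begin{lemma}\label{lem:symplectic}
Let $\mathbb U$ and $\mathbb U'$ be polarized variations of $\ZZ$-Hodge structure of the same odd weight on $S$, with Zariski dense symplectic monodromy. Suppose that $\mathfrak{sp}(\mathbb U_\QQ)$ and $\mathfrak{sp}(\mathbb U'_\QQ)$ are isomorphic local systems. Then, on a finite \'etale cover, there is an isomorphism of variations $\mathbb U_\QQ\simeq\mathbb U'_\QQ$ preserving the polarizations up to a constant.
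\end{lemma}

\begin{proof}
An element of the joint monodromy group $H$ which acts trivially on one variation is central in the symplectic group of the other. Thus both projections of $H$ are isogenies. All automorphisms of a complex symplectic Lie algebra are inner, so the two representations of $H$ are isomorphic and absolutely irreducible. The flat homomorphisms between them form a one-dimensional rational vector space. By (H1), it is a constant Hodge structure of weight zero, and hence of type $(0,0)$. The invariant symplectic form is unique up to a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
In (1), we have $X=\PP(H^3)$, of dimension $2h^{2,1}+1>m$. By Remark~\ref{rem:criterion}, there is no symmetric factor. Theorem~\ref{thm:B} shows that $f$ is a branch of a Hecke correspondence, and Lemma~\ref{lem:symplectic} gives the flat isomorphism of Hodge structures. It preserves the Hodge norm on $H^{3,0}$ up to a constant, so $f$ is an isometry.

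In (2), take $\VV=\bigwedge^gH^1$. Then $\fg(\VV)=\mathfrak{sp}(H^1)$, and $X$ is the Lagrangian Grassmannian. Its dimension $g(g+1)/2$ exceeds $3g-3$ for $g\ge4$. By Remark~\ref{rem:criterion}, Theorem~\ref{thm:C} applies. Lemma~\ref{lem:symplectic} then shows that the curves over $s$ and $f_j(s)$ have isogenous Jacobians.

Bardelli and Pirola \cite{BP89} proved that, for a very general curve of genus $g\ge4$, every smooth curve with isogenous Jacobian is isomorphic to it. Hence $s$ and $f_j(s)$ have the same image in $M_g$ for very general $s\in B$. By continuity, this holds for all $s\in B$.
\end{proof}

\begin{remark}
The bound $g\ge4$ is sharp. For $g=2,3$ the period map is dominant, and the real symplectic group supplies continuous families of local isometries.
\end{remark}

\end{document}
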